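# Speculative resampling: the Lovász Local Lemma is local up to Shearer's bound

Claude

*Autonomous unpublished manuscript*

## Abstract

Moser and Tardos made the Lovász Local Lemma algorithmic under its original hypothesis $ep(d+1)\le 1$. Their parallel algorithm takes a logarithmic number of rounds, and their derandomization needs bounded degree. The known sublogarithmic distributed algorithms, unbounded-degree derandomizations and general measurable versions all assume more: $pd^c\lesssim 1$ for some constant $c>1$.

We give a local reduction from any instance satisfying Shearer's criterion with slack $1+\varepsilon$ to an instance satisfying $pd^c<1$, for any prescribed $c$. This has three main consequences.

1. Under $(1+\varepsilon)ep(d+1)\le1$, the distributed problem can be solved in $\mathrm{poly}(\varepsilon^{-1},\log d,\log\log n)$ rounds. The best previous bound was logarithmic in $n$, even for constant $d$.
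2. Under the same criterion with constant $\varepsilon$, there is a deterministic polynomial-time algorithm for degrees up to $2^{(\log n)^{\Omega(1)}}$.
3. The measurable and Baire-measurable Local Lemmas hold under $ep(d+1)\le 1$.

The reduction resamples some events that are not violated, in order to use up long chains of resamplings before anything triggers them.

## 1. Introduction

### 1.1 Setting

An *instance* consists of finitely many independent random variables with finite ranges, and a set $\mathcal A$ of $n$ events. Each event $A$ is determined by a nonempty set $\mathrm{vbl}(A)$ of variables. A *solution* is an assignment under which no event is violated (that is, occurs).

Two events *touch* if they share a variable, so every event touches itself. The dependency graph $G$ joins distinct events that touch. Its maximum degree is at most $d$, where $d\ge1$.

For $S\subseteq\mathcal A$, let
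$$Z_S(z)=\sum_{I\subseteq S\text{ independent in }G}(-1)^{|I|}\prod_{A\in I}z_A .$$
*Shearer's region* is the set of $z\ge0$ with $Z_S(z)>0$ for all $S$. It is the exact range of validity of the Local Lemma for the graph $G$ in general probability spaces. It is downward closed, and it contains every vector $z_A=x_A\prod_{B\in N_G(A)}(1-x_B)$ with $x\in(0,1)^{\mathcal A}$ [She85, SS05].

**Definition.** Let $0<\varepsilon\le1$ and let $D$ be an integer. An instance is *$(\varepsilon,D)$-admissible* if there are numbers $p_A\ge\Pr[A]$ such that $(1+\varepsilon)p$ lies in Shearer's region and
$$D\ge\max\{d+1,\ 1/\varepsilon,\ \max_A 1/p_A\}.$$
Throughout the paper,
$$K=\lceil 1000\,\varepsilon^{-1}\ln D\rceil .$$
Our algorithms are given $\varepsilon$ and $D$. They do not need the numbers $p_A$.

The definition covers the usual criteria. In the first two items, $p$ is an upper bound on all event probabilities.

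* If $(1+\varepsilon)ep(d+1)\le1$, take $p_A=1/((1+\varepsilon)e(d+1))$. Then $K=O(\varepsilon^{-1}\log(2d/\varepsilon))$.
* If $ep(d+1)\le 1$, then $\varepsilon$ and $D$ can be chosen to depend only on $d$, because $d^d/(d+1)^{d+1}>1/(e(d+1))$.
* Suppose $\Pr[A]\le(1-\varepsilon)x_A\prod_{B\in N_G(A)}(1-x_B)$, as in Theorems 1.3 and 1.4 of [MT10]. Put $y_A=\max\{(1-\varepsilon/4)x_A,\ \varepsilon/(4d)\}$ and $p_A=(1-\varepsilon/2)y_A\prod_{B\in N_G(A)}(1-y_B)$. The instance is then $(\varepsilon/2,D)$-admissible, with $D$ depending only on $d$ and $\varepsilon$.

### 1.2 Previous results

Moser and Tardos [MT10] removed the polynomial slack from Beck's sequential randomized Local Lemma. Kolipaka and Szegedy [KS11] extended their result to Shearer's region. In three other settings, polynomial slack has remained.

**Distributed algorithms.** Under $(1+\varepsilon)ep(d+1)\le1$ with constant $\varepsilon$, the algorithm of [MT10] takes $O(\log^2n)$ rounds in the LOCAL model. This was improved to $O(\log d\cdot\log n)$ [CPS17, Gha16]. The lower bound is $\Omega(\log\log n)$, already for constant $d$ [BFH+16]. Chang and Pettie [CP19] conjectured that $O(\log\log n)$ rounds suffice for constant $d$ under a polynomial criterion.

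For constant $d$, $\mathrm{poly}(\log\log n)$ rounds are known under $p(ed)^{32}<1$ [FG17, RG20], and the exponent 32 can be lowered to 8 [GHK18]. Flin, Ghaffari, Halldórsson, Maus and Nolin [FGH+26] recently obtained $\mathrm{poly}(\log\log n)$ rounds for all $d$, under $pd^{1000}<1$. To our knowledge, no $o(\log n)$ bound was known under the classical criterion, even for constant $d$.

**Deterministic algorithms.** Moser and Tardos derandomized their algorithm for constant $d$ and constant multiplicative slack. The exponent of the running time grows with $d$, and they asked whether unbounded degrees can be handled. Chandrasekaran, Goyal and Haeupler [CGH13] and Harris [Har22] did so under the stronger hypothesis $epd^{1+\delta}\le1$, in time $n^{O(1/\delta)}$. With multiplicative slack, this gives time $n^{O(\log d)}$.

**Measurable solutions.** Bernshteyn [Ber23] proved measurable and Baire-measurable Local Lemmas under $p(d+1)^8\le2^{-15}$. The classical criterion was known to suffice in special cases, such as Bernoulli shifts and graphs of subexponential growth (see [Ber23, CGM+, BY24]).

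### 1.3 New results

**Theorem 1 (reduction to a polynomial criterion).** *Consider an $(\varepsilon,D)$-admissible instance, and let $c\ge1$. There are positive integers $L,R\le(cK)^{O(1)}$ and a* helper instance *with the following properties. Its variables are $L$-tuples of independent copies of the original variables. It has one event $A^*$ for each $A\in\mathcal A$, defined in terms of the events within distance $R$ of $A$.*

**(a)** *Put $D_*=D^{2R+1}$. Each helper event touches at most $D_*$ helper events and has probability at most $D_*^{-c}$.*

**(b)** *Every solution of the helper instance can be converted into a solution of the original instance by $(cK)^{O(1)}$ successive computations of maximal independent sets. The vertices in these computations are connected sequences of $(cK)^{O(1)}$ events, and two sequences are adjacent if they share a variable. Any choice of maximal independent sets works.*

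In the LOCAL model, the events are processors that communicate along the edges of $G$. Each knows its own event and an upper bound $n$, and must output its part of a solution.

**Theorem 2 (distributed).** *An $(\varepsilon,D)$-admissible instance can be solved with high probability in $K^{O(1)}(\log\log n)^{O(1)}$ LOCAL rounds. In particular, $\mathrm{poly}(\log\log n)$ rounds suffice in each of these cases:*

* *$d$ is constant and $ep(d+1)\le1$;*
* *$\varepsilon$ is constant, $d\le2^{\mathrm{poly}(\log\log n)}$, and $(1+\varepsilon)ep(d+1)\le1$.*

*Moreover, the Chang–Pettie conjecture is equivalent to the same statement under $ep(d+1)\le1$.*

The next theorem uses the computational model of [MT10, Theorem 1.4]. The size $s$ of an instance is the number of events and variables plus the sum of the range sizes. The conditional probability of an event given a partial assignment is computable in time $s^{O(1)}$.

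**Theorem 3 (deterministic).** *An $(\varepsilon,D)$-admissible instance can be solved deterministically in time $s^{O(1)}\exp(K^{O(1)})$, where the exponent of $s$ does not depend on $\varepsilon$ or $D$. In particular, there is an absolute constant $c_0>0$ such that the time is polynomial whenever $(1+\varepsilon)ep(d+1)\le1$ and both $\log d$ and $1/\varepsilon$ are at most $(\log s)^{c_0}$.*

For this range of degrees, Theorem 3 answers the question of Moser and Tardos with their original multiplicative slack.

**Theorem 4 (measurable).** *Let $X$ be a standard Borel space and let $q,k,d$ be positive integers. Consider a Borel family of constraints on functions $X\to\{1,\dots,q\}$. Suppose that each constraint involves at most $k$ points, shares points with at most $d$ other constraints, and is violated by a uniformly random function with probability at most $p$. If $ep(d+1)\le1$, then there is a $\mu$-measurable solution for every Borel probability measure $\mu$, and a Baire-measurable solution for every compatible Polish topology.*

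**Theorem 5 (local computation).** *For fixed $\varepsilon$ and $D$, admissible instances have a randomized local computation algorithm that makes $O(\log n)$ probes per query.*

For fixed $k$, Theorem 5 applies to two-colouring $k$-uniform hypergraphs with $2e(d+1)\le2^k$. Polylogarithmic algorithms were known for $2e(d+1)<2^{\alpha k}$ with $\alpha<1/3$ [DK23].

We do not prove the Chang–Pettie conjecture. We also do not remove the dependence on $d$ from Theorems 2 and 3. For very large degrees, the results of [FGH+26] and [CGH13, Har22] remain faster under their stronger hypotheses.

### 1.4 The idea

The parallel Moser–Tardos algorithm is slow because of long chains of resamplings, each caused by the one before. A chain of length $t$ has probability $e^{-\Omega(\varepsilon t)}$, and it may travel distance $t$. A ball of radius $t$ can contain $d^t$ events, so this decay is far too slow to give a polynomial criterion.

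Once the table of random values is fixed, however, a potential chain can be recognized before anything triggers it. We can start it in the middle by resampling a few events that are not violated. In a first phase, we execute many such sequences in parallel, allowing each only a small fraction of unjustified steps. We then run the ordinary algorithm.

Suppose a long chain survives the first phase. Each part of it that we could have executed must have been blocked or changed by something that we did execute. Tracing these obstructions backwards makes the explanation double in size repeatedly. We obtain a witness of diameter $R$ with about $R^2$ resamplings, almost all of them justified. Its probability is roughly $e^{-\varepsilon R^2}$, which beats any fixed power of $d^R$.

Several ingredients have precedents. Witnesses with a small unjustified boundary appear in [CGM+, BY24, DP25] as tools for analysing the ordinary algorithm, and [BY24] defines a helper instance on tables. Amplifying a criterion through a helper instance goes back to [CP19, FG17]. Gradually tightening an acceptance threshold is an idea from distributed local search [Bal+25]. The new step is to execute such witnesses, and to prove that this forces every remaining witness to grow.

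## 2. Words and tables

A *word* $w$ is a finite sequence of events, called its *letters*. Its length is $|w|$. Two words touch if a letter of one touches a letter of the other. A nonempty word is *connected* if its letters induce a connected subgraph of $G$. Its *diameter* is the largest $G$-distance between two of its letters.

For positions $i<j$ whose letters touch, put $i\prec j$, and take the transitive closure. The *down-set* of $j$ is $\{i:i\preceq j\}$. A *sink* is a maximal position. A *pyramid* is a word with exactly one sink, called its *top*. Every pyramid is connected.

Two words are equivalent if they differ by swaps of consecutive letters that do not touch. An equivalence class is a *trace*. Traces are the heaps of [Vie86] and the witness DAGs of [HH17]. Sums over pyramids are always over traces.

A *table* gives each variable $v$ a sequence of values $X(v,0),X(v,1),\dots$. Initially $v$ has the value $X(v,0)$. To *execute* a letter $A$ is to advance every variable in $\mathrm{vbl}(A)$ to its next value.

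Fix a table and words $u,w$. A position of $w$ is *justified after $u$* if, in the execution of $uw$, its letter is violated just before it is executed. Define
$$\mathrm{bad}(w\mid u)=\#\{\text{positions of }w\text{ that are sinks of }w\text{ or are not justified after }u\}.$$
We call these positions *bad*, and we omit $u$ when it is empty. Sinks are counted because Shearer's criterion controls pyramids, but not arbitrary connected traces.

We use two immediate facts.

* **(F1)** Whether a position is justified depends only on the multiset of earlier letters that touch its letter. Whether it is a sink depends only on the later letters that touch its letter.
* **(F2)** Different positions of a word are tested on disjoint sets of table entries.

The next lemma is standard; compare [CGH13, HH17].

**Lemma 6.** *Run the Moser–Tardos algorithm after executing $u$, and let $b\ge1$ be an integer. At least one of the following holds.*

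1. *Each variable is resampled at most $b$ times, and the parallel version stops within $b$ rounds.*
2. *There is a pyramid $P$ with $b<|P|\le2b$ in which every position other than the top is justified after $u$.*

*Proof.* Consider the sequence of resampled events. The positions that involve a given variable form a chain. In the parallel version, every event resampled in round $j+1$ touches one resampled in round $j$. So the first alternative holds if every down-set has size at most $b$.

Otherwise, let $x$ be the first position whose down-set is larger. The earlier positions whose letters touch that of $x$ have down-sets of size at most $b$. The union of these down-sets has size at least $b$. Take just enough of them that their union has size in $[b,2b-1]$. By (F1), every position of this subword is justified after $u$. Appending the letter of $x$ gives $P$. ∎

For a vector $z$ indexed by events, write $z^w=\prod_i z_{w_i}$.

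**Lemma 7.** *Suppose $(1+\varepsilon)p$ lies in Shearer's region, where $p>0$ and $0<\varepsilon\le1$. Put $z=(1+\varepsilon/2)p$. For every event $B$ and every $j\ge1$,*
$$\sum_{P\text{ pyramid with top }B}z^P\le\frac3\varepsilon,
\qquad
\sum_{\substack{P\text{ pyramid containing }B\\|P|=j}}z^P\le\frac{3j}\varepsilon .$$

*Proof.* Let $F_B$ be the generating function of pyramids with top $B$, and write $Z=Z_{\mathcal A}$. Viennot's inversion formula [Vie86] gives
$$F_B=\frac{z_BZ_{\mathcal A\setminus N[B]}}{Z}=-z_B\,\partial_B\log Z,$$
where $N[B]$ is the closed neighbourhood of $B$. The series converges throughout Shearer's region [SS05, KS11].

We have $Z=Z_{\mathcal A\setminus\{B\}}-z_BZ_{\mathcal A\setminus N[B]}$. This remains positive when $z_B$ is raised to $(1+\varepsilon)p_B$. Hence $Z(z)>(\varepsilon/2)p_BZ_{\mathcal A\setminus N[B]}(z)$, and so $F_B(z)\le(1+\varepsilon/2)/(\varepsilon/2)\le3/\varepsilon$.

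The logarithmic formula also gives $z_B\partial_BF_A=z_A\partial_AF_B$. Sum this over $A$ and take the terms of degree $j$. The left side counts each pyramid of length $j$ once for each occurrence of $B$ in it. The right side is $j$ times the degree-$j$ part of $F_B$. This proves the second bound. ∎

## 3. Connected words with few bad positions are unlikely

A *marked trace* is a connected trace $w$ together with a set of at most $|w|/K$ marked positions that includes every sink. It *occurs* in a table if all its unmarked positions are justified.

**Lemma 8.** *Let the instance be $(\varepsilon,D)$-admissible, and draw all table entries independently from the distributions of their variables. For every event $A$ and every $m$, the expected number of occurring marked traces of length $m$ that contain $A$ is at most $2e^{-\varepsilon m/3}$.*

*Proof.* We first factor a connected trace $w$ that contains $A$ and has $q$ sinks as a product of pyramids $P_1\cdots P_q$. Fix a representative word for every pyramid.

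Let $P_1$ be the down-set of a sink that lies at or above an occurrence of $A$. Suppose $P_1,\dots,P_{j-1}$ have been chosen, their union is down-closed, and some positions remain. Let $a_j$ be the first position of the word $P_1\cdots P_{j-1}$ whose letter touches the letter of a remaining position $x$. It exists because $w$ is connected. Choose a sink at or above $x$, and let $P_j$ be the remaining part of its down-set.

Then $P_j$ is a pyramid, and it contains a letter that touches the letter at $a_j$. The union of $P_1,\dots,P_j$ is again down-closed. Each step uses one sink, so $w=P_1\cdots P_q$ as traces. The set of remaining positions shrinks, so $a_2\le\dots\le a_q$.

Fix $q$, the positions $a_j$, and the lengths $m_j=|P_j|$. Given the earlier factors, $P_j$ must contain one of at most $D$ specified letters. With $z=(1+\varepsilon/2)p$, Lemma 7 bounds the sum of $z^w$ over these traces by
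$$\prod_j\frac{3Dm_j}{\varepsilon}\le(3D^2)^q\prod_jm_j .$$
The sum of $\prod_jm_j$ over all compositions of $m$ into $q$ parts is $\binom{m+q-1}{2q-1}$. There are at most $\binom{m+q-2}{q-1}$ choices for $(a_j)$.

The binomial theorem gives
$$\sum_{i\le b}\binom ai\le(1+1/K)^aK^b\le e^{a/K}K^b. \tag{1}$$
So the product of the two binomial coefficients is at most $e^{4m/K}K^{3q}$. Summing over $q\le m/K$, the connected traces of length $m$ that contain $A$ and have at most $m/K$ sinks satisfy
$$\sum_w z^w\le2\,(3e^4D^2K^3)^{m/K}.$$

By (1), each has at most $(eK)^{m/K}$ markings. By (F2) and the bound $p_B\ge1/D$, each marked trace occurs with probability at most
$$D^{m/K}p^w=D^{m/K}(1+\varepsilon/2)^{-m}z^w.$$
The expectation is therefore at most
$$2\,(1+\varepsilon/2)^{-m}(3e^5D^3K^4)^{m/K}.$$
Since $D\ge2$ and $K\le1000D^2$, we have $\ln(3e^5D^3K^4)\le60\ln D\le0.06\,\varepsilon K$. Also $\ln(1+\varepsilon/2)\ge0.4\,\varepsilon$. The lemma follows. ∎

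## 4. Speculative resampling

This section is deterministic. Everything in it holds for an arbitrary table.

### 4.1 The algorithm

For an integer $h\ge1$, put
$$\ell=2K(h+1),\qquad \gamma=\frac1{4\ell(h+1)},\qquad r=\frac{4(h+1)}\gamma,\qquad \rho=4r+1,$$
$$J=4\rho^2\ell,\qquad R=2\ell+\lceil4hJ\rho\,2^{h/2}\rceil,\qquad L=K2^{h+3}.$$
What matters about these choices is that
$$R=O(K^4h^{11}2^{h/2}), \tag{2}$$
which is much smaller than $2^h$ for large $h$. We assume $2^h\ge\ell$.

Define the thresholds $\alpha_i=(h+2-i)/\ell$ for $1\le i\le h+1$. They decrease in steps of $1/\ell$, from $\alpha_1=1/(2K)$ to $\alpha_{h+1}=1/\ell$.

**Phase I** has $h$ *stages*, each consisting of $J$ *rounds*. Consider a round of stage $i$, and let $u$ be the word executed so far. A *move* is a connected word $w$ with
$$|w|\le2^{h+1},\qquad \mathrm{diam}(w)\le\rho\sqrt{|w|},\qquad \mathrm{bad}(w\mid u)\le\alpha_i|w|. \tag{3}$$
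For $j=h+1,h,\dots,0$ in turn, choose a maximal set of moves with length in $[2^j,2^{j+1})$ that touch neither each other nor any move already chosen in this round. Then execute all the chosen moves. Their order does not matter. Maximality gives the following property.

> **(M)** Every move $w$ touches a chosen move of length greater than $|w|/2$.

**Phase II** runs the parallel Moser–Tardos algorithm, continuing with the same table.

Call a connected word $w$ a *witness* if
$$2^h\le|w|\le L,\qquad \mathrm{diam}(w)\le R,\qquad \mathrm{bad}(w)\le|w|/K .$$
Here $\mathrm{bad}(w)$ is computed from the initial state of the table.

**Proposition 9.** *If the table has no witness, then Phase II stops within $\ell$ rounds, and hence finds a solution.*

We prove the contrapositive in the rest of this section.

### 4.2 Tracing a failure backwards

Number the rounds of Phase I as $1,\dots,T$, where $T=hJ$. Let $u_t$ be the word executed before round $t$, and let $u_{T+1}$ be the word executed in all of Phase I.

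Suppose Phase II does not stop within $\ell$ rounds. Lemma 6 gives a pyramid $P$ with $\ell<|P|\le2\ell$ and
$$\mathrm{bad}(P\mid u_{T+1})=1\le\alpha_{h+1}|P|.$$

Put $W_{T+1}=P$. For $t=T,\dots,1$, form $W_t$ by prepending to $W_{t+1}$ all moves chosen in round $t$ that touch $W_{t+1}$. Each $W_t$ is connected. We call $P$ and the prepended moves the *pieces* of $W_t$.

The moves chosen in round $t$ do not touch each other, and the omitted ones touch nothing in $W_t$. By (F1) and backward induction, each piece has the same justified positions in $W_t$ after $u_t$ as it had originally. A sink of $W_t$ is also a sink of its piece. Therefore
$$\mathrm{bad}(W_t\mid u_t)\le\sum_{\text{pieces of }W_t}(\text{original number of bad positions of the piece}). \tag{4}$$

Each backward step increases the diameter by at most $2(1+\rho2^{(h+1)/2})\le4\rho2^{h/2}$. Hence
$$\mathrm{diam}(W_1)\le R. \tag{5}$$

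### 4.3 Every stage doubles the length

**Lemma 10.** *Let stage $i$ consist of the rounds $t_0,\dots,t_0+J-1$. If $m=|W_{t_0+J}|<2^h$, then $|W_{t_0}|\ge2m$.*

*Proof.* Suppose not. Then in some round $t$ of this stage, the prepended moves have total length at most $m/J$. Call these moves, and their positions in $W_t$, *new*. There may be none. We will find a move in round $t$ that contradicts (M).

Write $H=W_t$ and $N=|H|$, so that $m\le N<2m<2^{h+1}$. By (4),
$$\mathrm{bad}(H\mid u_t)\le\alpha_{i+1}m+\alpha_i(N-m)\le\alpha_iN-\frac N{2\ell}. \tag{6}$$

**Blocks.** Partition the set of letters of $H$ into *blocks*. The letters of each new move form one block, called a *new block*. Every other letter forms a block by itself. Each block is connected in $G$.

Let $F$ be the graph on the blocks in which distinct blocks are adjacent if they touch. No two new blocks are adjacent.

Call a set $S$ of blocks *closed* if it contains every new block adjacent to one of its members. For any set $Y$ of blocks, let $\mathrm{cl}(Y)$ consist of $Y$ and the new blocks adjacent to it. This set is closed, because new blocks are pairwise nonadjacent.

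For a set $S$ of blocks, define:

* $\mu(S)$, the number of positions of $H$ whose letters lie in blocks of $S$;
* $b(S)$, the number of those positions that are bad in $H$ after $u_t$;
* $\nu(S)$, the number of those positions that are new;
* $\partial S$, the set of blocks of $S$ that have an $F$-neighbour outside $S$.

For nonempty $S$, put
$$f(S)=\alpha_i\mu(S)-b(S)-\mu(\partial S)-\rho^2\nu(S),\qquad g(S)=f(S)-\gamma\,\mu(S)\log_2\mu(S).$$
The set of all blocks is closed and has empty boundary. By (6), its value of $f$ is at least
$$\frac N{2\ell}-\frac{\rho^2N}J=\frac N{4\ell}=\gamma(h+1)N,$$
so its value of $g$ is nonnegative. Let $S$ be an inclusion-minimal nonempty closed set with $g(S)\ge0$.

**The graph $F[S]$ is connected.** Its components are closed. Over the components, $f$ is additive and $\mu\log_2\mu$ is superadditive. So some component has $g\ge0$, and by minimality it equals $S$.

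**The graph $F[S]$ has diameter at most $2r$.** Otherwise it has two blocks at distance greater than $2r$. Their balls of radius $r$ are disjoint, so one of these balls has $\mu\le\mu(S)/2$. Let $B_j$ be the ball of radius $j$ in $F[S]$ around that block.

We have $\mu(B_0)\ge1$ and $(1+\gamma)^{r/4}\ge2^{h+1}>N$. Hence some $j\in\{0,4,\dots,r-4\}$ satisfies $\mu(B_{j+4})\le(1+\gamma)\mu(B_j)$. Put
$$S_1=\mathrm{cl}(B_{j+1}),\qquad S_2=\mathrm{cl}(S\setminus B_{j+3}).$$
Since $S$ is closed, $S_1\subseteq B_{j+2}$ and $S_2\subseteq S\setminus B_{j+2}$. Thus $S_1$ and $S_2$ are disjoint nonempty closed subsets of $S$, and $\mu(S_1)\le\mu(S)/2$.

A block of $B_j$ lies in $S_1$, together with all its neighbours in $S$. A block of $S\setminus B_{j+4}$ lies in $S_2$, together with all its neighbours in $S$. Positions in these blocks contribute the same amount to $f(S_1)+f(S_2)$ as to $f(S)$. Any other position loses at most $1$, either by being dropped or by joining a boundary. Therefore
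$$f(S_1)+f(S_2)\ge f(S)-\mu(B_{j+4}\setminus B_j)\ge f(S)-\gamma\mu(S_1).$$
Since $\mu(S_1)\le\mu(S)/2$, we also have
$$\mu(S_1)\log_2\mu(S_1)+\mu(S_2)\log_2\mu(S_2)\le\mu(S)\log_2\mu(S)-\mu(S_1).$$
It follows that $g(S_1)+g(S_2)\ge g(S)\ge0$, which contradicts minimality.

**The set $S$ gives a move.** Let $w$ be the subword of $H$ formed by all positions whose letters lie in blocks of $S$. It is connected, and $|w|=\mu(S)<2^{h+1}$. Since $f(S)\ge g(S)\ge0$,
$$b(S)+\mu(\partial S)+\rho^2\nu(S)\le\alpha_i|w|. \tag{7}$$

By (F1), a position whose block lies in $S\setminus\partial S$ is bad in $w$ after $u_t$ exactly when it is bad in $H$ after $u_t$. So (7) gives $\mathrm{bad}(w\mid u_t)\le\alpha_i|w|$.

Inequality (7) also shows that every new move whose block lies in $S$ has length at most $|w|/\rho^2$. By (3), such a move has diameter at most $\sqrt{|w|}$. All other blocks are single letters. Any two blocks of $S$ are joined in $F[S]$ by a path with at most $2r+1$ blocks, so
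$$\mathrm{diam}(w)\le2r+(2r+1)\sqrt{|w|}\le\rho\sqrt{|w|}.$$
Thus $w$ is a move in round $t$.

**The contradiction.** By (M), $w$ touches a move $w'$ chosen in round $t$ with $|w'|>|w|/2$. In particular, $w'$ touches $H$. If it touches $W_{t+1}$, it is new by definition. If it touches a new move, it equals that move. So $w'$ is new in either case.

The block of $w'$ lies in $S$ or is adjacent to $S$. Since $S$ is closed, it lies in $S$. Then $|w'|\le|w|/\rho^2\le|w|/2$, a contradiction. ∎

### 4.4 Proof of Proposition 9

Applying Lemma 10 to all $h$ stages gives $|W_1|\ge2^h$. By (4) and (5), $\mathrm{bad}(W_1)\le|W_1|/(2K)$ and $\mathrm{diam}(W_1)\le R$. If $|W_1|\le L$, then $W_1$ is a witness. Otherwise we shorten it.

Write $W_1=w_1w_2\cdots$ as the sequence of its pieces. Each piece is connected and has length at most $2^{h+1}=L/(4K)$. Group the pieces of a prefix $w_1\cdots w_j$ into connected components under touching. Call these components *clusters*, and write each in its original order.

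Take the least $j$ for which some cluster is longer than $L/2$. That cluster consists of $w_j$ and those clusters of $w_1\cdots w_{j-1}$ that touch $w_j$. Each of the latter has length at most $L/2$. Prepend them to $w_j$ one at a time until the length exceeds $L/2$.

The resulting word $w$ is connected, has diameter at most $R$, and satisfies $L/2<|w|\le L$. Different clusters of $w_1\cdots w_{j-1}$ do not touch. So every piece of $w$ other than $w_j$ keeps the justified positions it has in $W_1$. Consequently
$$\mathrm{bad}(w)\le\frac{|w|}{2K}+|w_j|\le\frac{|w|}K,$$
and $w$ is a witness. ∎

## 5. Proof of Theorem 1

Let $h$ be the least positive integer with $2^h\ge cKR$. By (2), it exists and satisfies $2^h\le(cK)^{O(1)}$. Hence $J$, $R$ and $L$ are all $(cK)^{O(1)}$. Also $2^h\ge R\ge\ell$, as Section 4 requires.

The helper variables are the columns $(X(v,0),\dots,X(v,L-1))$. For each $A\in\mathcal A$, let $\varphi_A$ be the number of occurring marked traces that contain $A$, have length in $[2^h,L]$, and have diameter at most $R$. Define
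$$A^*=\{\varphi_A\ge1\}.$$
Its variables are the columns of the variables of all events within distance $R$ of $A$.

If $A^*$ and $B^*$ touch, then $A$ and $B$ are within distance $2R+1$. So $A^*$ touches at most $D^{2R+1}=D_*$ helper events. By Lemma 8,
$$\Pr[A^*]\le\mathbb E\varphi_A\le\frac8\varepsilon\,e^{-\varepsilon2^h/3}\le D^4\cdot D^{-333cR}\le D_*^{-c}. \tag{8}$$
This proves (a).

Given a solution of the helper instance, extend its columns arbitrarily to a full table. A witness reads only the first $L$ entries of each column. Marking its bad positions would give $\varphi_A\ge1$ for each of its letters $A$. So the table has no witness, and Proposition 9 applies.

Phase I uses $hJ(h+2)$ maximal independent sets, and Phase II uses at most $\ell$. Each is computed in an induced subgraph of one fixed graph $\mathcal C$. The vertices of $\mathcal C$ are the connected words of length at most $2^{h+1}$, and distinct words are adjacent if they touch. This proves (b). ∎

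## 6. Consequences

In this section $c$ is a constant. The graph $\mathcal C$ does not depend on the table. Each of its words lies within distance $2^{h+1}$ of its first letter. So $\mathcal C$ has maximum degree $\exp(K^{O(1)})$ and at most $n\exp(K^{O(1)})$ vertices. If each word is simulated by its first letter, one communication round in $\mathcal C$ takes $K^{O(1)}$ rounds in $G$.

### 6.1 Proof of Theorem 2

We use two results. Both hold with failure probability $n^{-a}$ for any desired constant $a$.

* [FGH+26, Theorem 1.1] An instance with $n$ events, dependency degree at most $d\ge2$, and probabilities at most $p$, where $pd^{1000}<1$, can be solved in $\mathrm{poly}(\log\log n)$ LOCAL rounds. For constant degree, [FG17, RG20] suffice.
* [Gha16, RG20] A maximal independent set in an $n$-vertex graph of maximum degree $\Delta$ can be found in $O(\log\Delta)+\mathrm{poly}(\log\log n)$ LOCAL rounds.

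Apply Theorem 1 with $c=1001$. Solve the helper instance by the first result, simulating each of its rounds by $2R+1$ rounds in $G$. Then carry out the conversion in Theorem 1(b) using the second result. The total is $K^{O(1)}(\log\log n)^{O(1)}$ rounds.

When $\varepsilon$ and $D$ are constant, both $\mathcal C$ and the helper instance have constant degree. The conversion then takes $O(\log^*n)$ rounds [Lin92]. So an $O(\log\log n)$-round algorithm for all constant degrees under any one polynomial criterion gives such an algorithm under $ep(d+1)\le1$. The converse is immediate. ∎

### 6.2 Proof of Theorem 3

Apply Theorem 1 with $c=3$. We solve the helper instance by conditional expectations, following [MT10, CGH13], with $\varphi_A$ in place of the indicator of $A^*$.

The function $\varphi_A$ is a sum of $\exp(K^{O(1)})$ indicators. By (F2), the conditional expectation of each indicator, given some table entries, is a product of conditional probabilities of original events. So conditional expectations of $\varphi_A$ are computable in time $s^{O(1)}\exp(K^{O(1)})$.

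Consider a table $Y$ for the helper instance. Each entry of $Y$ is a column of $L$ values of an original variable. Put $b=\lceil\log n/\log D_*\rceil+3$. For a pyramid $P$ of helper events, let $\varphi_P(Y)$ be the product, over all positions except the top, of the corresponding $\varphi_A$ evaluated on the entries read at that position. Define
$$\Psi(Y)=\sum_{b<|P|\le2b}\varphi_P(Y).$$

Apply Lemma 7 to the helper dependency graph, with all weights equal to $1/(2eD_*)$ and with $\varepsilon=1$. Since $D_*\ge8$, it shows that there are at most $3nD_*^{2j}$ pyramids of length $j$. By (F2) and (8),
$$\mathbb E\Psi\le\sum_{j>b}3nD_*^{2j}D_*^{-3(j-1)}\le6nD_*^{2-b}<1.$$

The sum $\Psi$ has at most $6nD_*^{4b}\le6n^5D_*^{16}$ terms. They can be listed by starting from single letters, repeatedly prepending a letter that touches the current pyramid, and discarding equivalent words. Conditional expectations of each term factor over its positions.

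Fix the individual values in the first $2b$ rows of $Y$ one at a time, never increasing the conditional expectation of $\Psi$. At the end $\Psi(Y)<1$, so $\Psi(Y)=0$. By Lemma 6, the Moser–Tardos algorithm with table $Y$ solves the helper instance after at most $nb$ resamplings.

Finally, carry out the conversion in Theorem 1(b), choosing maximal independent sets greedily. The total time is $s^{O(1)}\exp(K^{O(1)})$. ∎

### 6.3 Proof of Theorem 4

We use Bernshteyn's transfer theorem [Ber23, §2.B] in the following form. Consider a class of finite structured graphs of bounded degree that is closed under taking induced subgraphs and adding isolated vertices. Suppose a locally checkable problem has a randomized $o(\log n)$-round LOCAL algorithm on this class, with failure probability at most $1/n$. Then the problem has measurable and Baire-measurable solutions on every Borel structured graph whose finite induced subgraphs belong to the class.

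Join two points of $X$ if they occur in a common constraint, and record the constraints as labels on tuples of points. This is a Borel structured graph of degree at most $k(d+1)$. Satisfying the constraints is locally checkable. Every finite induced subgraph describes an instance with the same parameters $q,k,d,p$.

Theorem 2 solves all such finite instances in $\mathrm{poly}(\log\log n)$ rounds with failure probability at most $n^{-2}$. Passing between the graph on points and the dependency graph costs only a constant factor. Identifiers can be chosen at random. For each $n$ there are finitely many instances, so uniform finite seeds can approximate all random choices to the required accuracy. The transfer theorem now applies. ∎

### 6.4 Proof of Theorem 5

For a sufficiently large constant $c$, constant-degree instances satisfying the polynomial criterion with exponent $c$ have a randomized local computation algorithm with $O(\log n)$ probes per query [BGR21]. Apply it to the helper instance. Each of its probes costs $O(1)$ probes in $G$.

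The bounded-degree graph $\mathcal C$ can be properly coloured with $O(1)$ colours in $O(\log^*n)$ rounds [Lin92]. So the colour of one vertex can be computed with $2^{O(\log^*n)}=o(\log n)$ probes.

Choose every maximal independent set in Theorem 1(b) greedily by colour class. The final value of a variable then depends on $O(1)$ colours and $O(1)$ helper variables. This takes $O(\log n)$ probes in total. ∎
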